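\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\uP}{\underline P}
\newcommand{\uG}{\underline G}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Nowhere-stability of Einstein--scalar fields]{Nowhere-stability of spherically symmetric Einstein--scalar fields with negative cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{83, 35}
\keywords{Anti-de Sitter space, islands of stability, trapped spheres, blue shift, Lagrangian coordinates}

\begin{abstract}
We study the spherically symmetric Einstein--massless scalar field system with negative cosmological constant and reflecting boundary condition. We show that every solution, small or large, which stays regular and free of horizons forever is a limit of open sets of solutions which form a trapped sphere. The data are measured in a scale-critical norm for which the problem is Cauchy stable. In this norm the eternal solutions are therefore nowhere dense, and there are no islands of stability.
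\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Einstein equations for a massless scalar field $\phi$, with cosmological constant $-3$, read
\begin{equation}\label{einstein}
\operatorname{Ric}(\mathbf g)+3\mathbf g=2\,d\phi\otimes d\phi,\qquad \Box_{\mathbf g}\phi=0 .
\end{equation}
We consider spherically symmetric solutions in $3+1$ dimensions with a regular centre, under the reflecting condition that $\phi$ be constant on the conformal boundary $\I$. The solution with constant $\phi$ is anti-de Sitter space (AdS). We write the area radius as $r=\tan(y/2)$, so that the centre is $y=0$ and $\I$ is $y=\pi$. Data are posed on the outgoing light cone of a point of the centre. On such a cone we encode $\phi$ by
\[
G=r(1+r^2)\,\partial_r\phi+\phi-\int_0^r \varrho^2\,\partial_r\phi(\varrho)\,d\varrho ,
\]
which near the centre is $\partial_r(r\phi)$ to leading order. Let $\X$ be the set of Lipschitz functions $G$ of $y\in[0,\pi]$, modulo constants, which have finite mass and are compatible with the boundary condition. These are two scalar conditions, written out in Section \ref{sec_lagrange}. Each $G_0\in\X$ launches a unique local solution.

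We call the solution \emph{regular} as long as the outgoing cones from the centre reach $\I$ and $G$ is Lipschitz. It is \emph{regular through $J$ reflections} if this lasts until the initial light front has returned to the centre $J$ times, and it is \emph{eternal} if this holds for every $J$. For a function on an interval $I$ we use the Besov $B^{1/2}_{2,1}$ seminorm
\begin{equation}\label{besov}
\|F\|_I=\int_0^{|I|}\|F(\cdot+s)-F\|_{L^2(I\cap(I-s))}\,\frac{ds}{s^{3/2}},
\end{equation}
and we measure distances in $\X$ by
\[
\|G\|_\X=\|G\|_{[0,\pi]}+\|G_y\|_{L^1(0,\pi)}+\|G_y\|_{L^\infty(\{\sin y\le 1/2\})}.
\]
The first two terms are invariant under rescaling of $y$. The third one keeps concentration away from the two ends of the initial cone. In this norm, regularity through $J$ reflections is an open condition (Proposition \ref{prop_pulse} with $\alpha=0$). We prove the following.

\begin{Th}\label{th_main}
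There is an absolute constant $C$ with the following property. If the solution with datum $G_0\in\X$ is regular through $J\ge1$ reflections, then the ball of radius $CJ^{-1/2}$ around $G_0$ contains a nonempty open subset of $\X$ all of whose solutions form a trapped sphere. In particular no eternal solution is stable, and the data of eternal solutions are nowhere dense in $\X$.
\end{Th}

The physical meaning is as follows. Dafermos and Holzegel \cite{DH} conjectured that arbitrarily small perturbations of AdS can form black holes. Bizo\'n and Rostworowski \cite{BR} found numerical evidence for this in the model \eqref{einstein}, and suggested that the instability is generic. Soon afterwards, time-periodic solutions were computed which appear to be stable \cite{MR}, and heuristic arguments were given for the stability of many horizonless solutions \cite{DHMS}. It has since been debated whether such ``islands of stability'' fill an open set of data; see the discussion in \cite{M2}, and \cite{CS} for recent work on the periodic solutions. Theorem \ref{th_main} answers this at critical regularity. For an open and dense set of data of any size, regularity ends after finitely many reflections. This contrasts with the case of zero cosmological constant, where all data with small total variation disperse \cite{C93}. The theorem does not exclude stability in smoother norms. Nor does it assert that every loss of regularity is accompanied by a trapped sphere.

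The closest earlier results are due to Moschidis. He proved the instability of AdS, in low regularity norms, for null dust with an inner mirror \cite{M1} and for massless Vlasov matter \cite{M2}, and he has announced in lectures an analogue for a conformally coupled scalar field. See \cite{KM} for a recent account of the subject, and \cite{HS} for well-posedness near $\I$. These results construct particular families of data near AdS, and they rely on the explicit geometry of AdS. In Theorem \ref{th_main} the base solution is arbitrary. Nothing is known about its long time behaviour, so the decisive estimates must have constants which do not depend on it.

Our strategy is borrowed from the work of Inci and Li \cite{IL} on the 2D Euler equations. They add a pulse of fixed norm and shrinking support to a general base solution, and they use two facts: the vorticity is frozen into the flow, and the flow depends well on the data in Lagrangian coordinates. (Koch \cite{K} used such pulses to turn Lagrangian stretching into instability; see also \cite{AS}.) Here the particles are the radial light rays, the Lagrangian coordinates are null coordinates, and the one-form $G\,dy$ is frozen at small scales, up to cubic errors. A pulse of amplitude $\alpha$ thus has amplitude $\alpha\Lambda_j$ at its $j$-th passage through the centre, where $\Lambda_j$ is the compression of the rays, that is, the blue shift. The pulse in turn compresses the rays just behind it. This last effect is the energy transfer to a trailing beam exploited in \cite{M1,M2}; see also \cite{DFLY}.

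We show that a single pulse of size comparable to $B^{-1/2}$ multiplies $B=\sum_{j<J}\Lambda_j^2$ by a fixed factor larger than one, whatever the base solution. The perturbed solution can then serve as the next base solution. In this way $B$ is driven to infinity, at a total cost given by a geometric series. A final pulse is amplified so strongly that it collapses, as in Christodoulou's work \cite{C91,C99}. To start the process we observe that every solution has a ray with $B\ge J/\pi^2$.

\section{A Lagrangian formulation of the Einstein--scalar field equations}\label{sec_lagrange}

Write $\mathbf g=-\Omega^2du\,dv+r^2\mathbf g_{\mathbb S^2}$. Outgoing rays, or cones, are the lines $u=\mathrm{const}$, and ingoing rays are the lines $v=\mathrm{const}$. Define the mass $m$ by $\mathbf g(\nabla r,\nabla r)=1+r^2-2m/r$, and set
\[
\lambda=y_v,\quad \nu=-y_u,\quad W=r+r^3,\quad \mu=\frac{2m}{W},\quad
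\omega=\frac{W_y}{W}\,\frac{\mu}{1-\mu},
\]
\[
P=2r\phi_v/y_v,\qquad \uP=2r\phi_u/y_u .
\]
A sphere is trapped if $\lambda<0<\nu$. Where $\lambda,\nu>0$, the standard spherically symmetric form of \eqref{einstein} becomes
\begin{align}
\lambda_u&=-\omega\nu\lambda, & \nu_v&=\omega\lambda\nu,\label{eq_y}\\
m_v&=\tfrac14(1-\mu)\lambda P^2, & m_u&=-\tfrac14(1-\mu)\nu\uP^2,\label{eq_m}\\
(\lambda P)_u&=\lambda\nu\uP/\sin y, & (\nu\uP)_v&=-\lambda\nu P/\sin y,\label{eq_P}
\end{align}
with $m=0$ at the centre. By the wave equation there is a function $\sigma$, vanishing at the centre, with $\sigma_v=r^2\phi_v$ and $\sigma_u=-r^2\phi_u$. Put
\[
\Psi=\phi-\sigma,\qquad G=P+\Psi,\qquad \uG=\uP+\phi+\sigma .
\]
This is the function $G$ of the introduction. Since $\sin y=2r/(1+r^2)$, equations \eqref{eq_y} and \eqref{eq_P} give
\begin{equation}\label{eq_G}
G_u=\omega\nu P,\qquad \uG_v=-\omega\lambda\uP,\qquad \Psi_v=\lambda P\cot y .
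\end{equation}
Time reversal $(u,v)\mapsto(-v,-u)$ preserves the equations and exchanges $(\lambda,P,G)$ with $(\nu,\uP,\uG)$.

By the last equation in \eqref{eq_G}, on each cone
\begin{equation}\label{average}
\Psi=\frac1{\sin y}\int_0^yG\cos y'\,dy' .
\end{equation}
The total mass is finite exactly when
\begin{equation}\label{finite_mass}
\int_0^\pi G\cos y\,dy=0 .
\end{equation}
In that case $\Psi$ is an average of $G$ over $[0,y]$ for $y\le\pi/2$, and over $[y,\pi]$ for $y\ge\pi/2$. In particular $P=G-\Psi$ vanishes at both ends.

The first equation in \eqref{eq_m} is solved by $1-\mu=c/g$, where
\begin{equation}\label{speed}
g=\exp\Big(-\int_y^\pi\frac{P^2}{2W}\Big),\quad
c=\frac1W\int_0^y gW_y,\quad c_y=\omega c=\frac{W_y}{2W^2}\int_0^y gP^2 .
\end{equation}
Label the cones by the boundary time $t$, with $dt/du=\nu|_\I$. The ingoing rays are then the curves $dy/dt=-c$, and
\begin{equation}\label{transport}
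G_t-cG_y=c_yP,\qquad G(t,\pi)=\F(G(t)),
\end{equation}
where
\[
\F(G)=-c(0)G(0)+\int_0^\pi(cG\sin y-c_y\Psi\cos y)\,dy .
\]
The inflow condition in \eqref{transport} is the time derivative of \eqref{finite_mass}. This reduction is modelled on \cite{C86}. The two conditions which define $\X$ are \eqref{finite_mass} and $G(\pi)=\F(G)$.

Conversely, take a Lipschitz solution of \eqref{transport} with datum in $\X$, and define $\uP$ by $c\uP=-\int_0^ycP/\sin y'$. Integration by parts gives
\begin{align*}
-c\uP&=c\Psi\cos y-c(0)G(0)+\int_0^y(cG\sin y'-c_y\Psi\cos y')\,dy'\\
&=(\Psi_t-c\Psi_y)\sin y .
\end{align*}
This yields \eqref{eq_P}. It also shows that $\uP$ vanishes on $\I$ and, by \eqref{weak_lip} below, that $\uP$ is Lipschitz. The two sides of the second equation in \eqref{eq_m} solve the same linear equation in $v$ and vanish at the centre. So we recover a solution of \eqref{einstein} with $\phi$ constant on $\I$, and
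\begin{equation}\label{reflection}
G=\uG\ \text{ at the centre},\qquad G+\uG=\mathrm{const}\ \text{ on }\I .
\end{equation}

\begin{Lemma}\label{lemma_local}
For $G_0\in\X$, problem \eqref{transport} has a unique Lipschitz solution, for a time which depends only on the Lipschitz norm of $G_0$. The same holds for a Lipschitz datum on $[0,y_1]$, $y_1\le1$, in its domain of dependence.
\end{Lemma}

\begin{proof}
Let $G$ be Lipschitz, not necessarily subject to \eqref{finite_mass}. Then $P=O(y)$ near $0$ and $(P\sin y)_y=G_y\sin y$. Also $W\sim y/2$ at $0$ and $W\sim8(\pi-y)^{-3}$ at $\pi$. From \eqref{speed} one reads off that $0<c(0)\le c\le1$, that $c_y=O(\sin y)$, and that $c_y$ and $c_yP$ are Lipschitz (near $\pi$, after one integration by parts). For the difference $\Delta$ of two such functions the same formulas give
\begin{equation}\label{weak_lip}
\sup\big(|\Delta c|+|\Delta c_y|\big)+|\Delta\F|\le C\Big(\sup_{y\le1/2}|\Delta G|+\|\Delta G\|_{L^1}\Big)
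\end{equation}
and $\sup|\Delta(c_yP)|\le C\sup|\Delta G|$. Here $C$ depends only on the supremum norms and on the Lipschitz norms on $[0,1/2]$.

Given $\tilde G$ on $0\le t\le T$ with $\tilde G(0)=G_0$, solve the linear transport problem whose speed, source and inflow are computed from $\tilde G$. Its solution $G$ is continuous because $G_0(\pi)=\F(G_0)$. The inflow does not reach the set $y\le\pi-t$. For small $T$ we thus have $|G_y|\le\operatorname{Lip}(G_0)+1$ on that set, and $G_t$ is bounded there by the equation. By \eqref{weak_lip}, the same two bounds for $\tilde G$ control the Lipschitz constant of the inflow, up to a term $O(T)$ coming from $y>\pi-t$. Hence the iterates are uniformly Lipschitz. The same splitting shows that the square of the iteration map is a contraction in the supremum norm.

For a datum on $[0,y_1]$ one normalises $g$ to be $1$ at the centre. There is then no inflow, and the same iteration applies.
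\end{proof}

We now fix Lagrangian labels. Let the initial cone be $u=0$, let the centre be $v=u$, and let $\I$ be $v=u+\pi$. A ray then keeps its label modulo $\pi$ through all reflections, and $\lambda=\nu$ on both boundaries. On the initial cone we take $y(0,v)$ smooth, with $\lambda>0$, $y(0,v)=v$ for $v\le3$, and $\lambda(0,\pi)=1/c(0)$. The last condition makes $\lambda$ continuous across the rays $v\in\pi\mathbb Z$. For perturbations of a given solution we use the same function $y(0,v)$, and their $\lambda$ may jump across these rays. Regularity through $J$ reflections means regularity for $0\le u\le J\pi$.

For $\xi\in[1,2]$ put $\xi_j=\xi+j\pi$. The broken ray which starts at $(0,\xi)$ meets the centre at the points $(\xi_j,\xi_j)$. Its blue shifts and their square sums are
\[
\Lambda_j=\frac1{\lambda(\xi_j,\xi_j)},\qquad B_J=\sum_{0\le j<J}\Lambda_j^2 .
\]

Finally, differentiating $\omega$ and using \eqref{eq_y}, \eqref{eq_m} and \eqref{eq_G}, we obtain
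\begin{gather}
|(\omega\nu)_v|+\omega\lambda\nu|\cot y|\le C\lambda\nu\Big(\frac{P^2}{y^2}+\frac m{y^3}\Big),\label{coefficient}\\
(\lambda G_v)_u=\lambda\big((\omega\nu)_v-\omega\lambda\nu\cot y\big)P .\label{frozen}
\end{gather}
The constant depends only on upper bounds for $(1-\mu)^{-1}$ and $m/y$. The right side of \eqref{frozen} is cubic and contains no derivative of $G$. This identity takes the place of the conservation of vorticity.

\section{Amplification of the blue shift by a pulse}

Fix once and for all a nonzero $\chi\in C_c^\infty((-1,0))$. Given $\xi\in[1,2]$, let $\chi_n(v)=\chi(n(v-\xi))$ on $[0,\pi]$, extended with period $\pi$. This pulse lies just ahead of the ray $\xi$, which we call the marked ray. From now on $C$ and $c_0$ denote positive absolute constants. Constants written $C'$ may depend on the base solution and on $\alpha$, but not on $n$.

\begin{Prop}\label{prop_pulse}
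There is an absolute constant $\eta>0$ with the following property. Let $G$ be regular for $0\le u\le U$, where $\xi_{J-1}<U<\xi_J$. Let $\alpha\ge0$ satisfy $\alpha^2B_J\le\eta$, and let $G^n_0\in\X$ satisfy
\begin{equation}\label{data}
\|G_0^n-G_0-\alpha\chi_n\|_\X\to0 .
\end{equation}
Then $G^n$ is regular for $0\le u\le U$ when $n$ is large. On the cone $u=U$, with $\lambda_\ast=\lambda(U,\xi_J)$,
\begin{gather}
\limsup_{n\to\infty}\big\|\lambda_\ast(G^n-G)-(-1)^J\alpha\chi_n\big\|_{[U,U+\pi]}\le C\alpha^3B_J,\label{shape}\\
\limsup_{n\to\infty}\ \sup_v|\log(\lambda^n/\lambda)|\le C\alpha^2B_J .\label{jacobian}
\end{gather}
Moreover
\begin{equation}\label{gain}
\liminf_{n\to\infty}\Lambda_j^n\ge\Lambda_j\exp(c_0\alpha^2B_{j+1}),\qquad 0\le j<J .
\end{equation}
\end{Prop}

We first need a lemma which describes one passage of a small wave through the centre. For an interval $I$ let $T(I)=\{(u,v)\in I^2:u\le v\}$. We write $z=v-u$, and $f(v)=G(v,v)$ for the signal at the centre. For $0<h\le\infty$ define $\|F\|_{I,h}$ by inserting the weight $\min(1,(h/s)^{1/4})$ in \eqref{besov}. We will often use the scale invariant embedding $\operatorname{osc}_IF\le C\|F\|_I$.

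\begin{Lemma}\label{lemma_centre}
There is an absolute constant $\eta_0>0$ with the following property. Suppose that on the segment $I=[u_1,u_1+\ell]$ of the cone $u=u_1$ the function $G$ is Lipschitz and
\begin{equation}\label{segment}
y<1,\qquad \sup\lambda<2\inf\lambda,
\end{equation}
and that $\|G(u_1,\cdot)\|_I<\eta_0$. Then the solution exists on $T(I)$. There $\lambda$ and $\nu$ are comparable to one constant, and $|G_v|+|\uG_u|\le C\sup_I|G_v(u_1,\cdot)|$. For each $[a,b]\subset I$ the number $N=\|G(a,\cdot)\|_{[a,b]}$ is at most $2\eta_0$, and the following hold in $T([a,b])$.
\begin{enumerate}
\item[(a)] $|P|+|\uP|\le CN$. Along every ray $\int\omega\,|dy|\le CN^2$. Along every ingoing ray $\int|\uP|\,|dy|/y\le CN$.
\item[(b)] $\mu\le Ce(z)^2$, where $z^{1/2}e(z)$ is nondecreasing and $\int_0^\infty e\,dz/z\le CN$. Also $\|\mu(\cdot-z,\cdot)\|_{L^2}\le Cz^{1/2}$.
\item[(c)] For every $h$,
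\[
\|f-G(a,\cdot)\|_{[a,b],h}+\|\uG(\cdot,b)-f\|_{[a,b],h}\le CN^2\|f\|_{[a,b],h}.
\]
In particular $\|f\|_{[a,b]}$ is comparable to $N$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider a part $u\le u'$ of $T(I)$ on which the solution exists. On it define
\[
D_s(v)=\sup_{u\le v}|G(u,v+s)-G(u,v)|,
\]
extended by zero, and
\[
\N=\int_0^\infty\|D_s\|_{L^2}\frac{ds}{s^{3/2}},\qquad
e(z)=z^{-1/2}\int_0^z\|D_s\|_{L^2}\frac{ds}s .
\]
Then $e\le\N$ and $\int_0^\infty e\,dz/z=2\N$. We make the bootstrap assumptions that $\N\le2\eta_0$, that $\mu\le1/2$, and that $\int\omega\,|dy|\le1$ along all rays. By \eqref{eq_y}, the functions $\lambda$, $\nu$ and $y/z$ are then comparable to one constant. Hence $\omega\nu$ and $\omega\lambda$ are comparable to $\mu/z$.

Let $p_z(v)=\sup_{v-u\le z}|P(u,v)|$. By \eqref{average},
\[
p_z(v)\le C\int_0^zD_s(v-s)\frac{ds}s,\qquad\text{so}\qquad \|p_z\|_{L^2}\le Cz^{1/2}e(z).
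\]
By \eqref{eq_m} we have $\mu(v-z,v)\le Cz^{-1}\int_{v-z}^vp_z^2$. Put $q(z,v)=(|P|+\sqrt\mu\,)(v-z,v)$. Using also the embedding on each cone, we obtain
\begin{equation}\label{q_bounds}
\mu\le Ce(z)^2,\qquad q\le C\N,\qquad \|q(z,\cdot)\|_{L^2}\le Cz^{1/2}e(z).
\end{equation}
In particular $\int\omega\,|dy|\le C\N^2$ along all rays.

Now compare the rays $v$ and $v+s$, writing $\delta F=F(u,v+s)-F(u,v)$. By \eqref{eq_G},
\[
(\delta G)_u=\omega\nu\,\delta G-\omega\nu\,\delta\Psi+\delta(\omega\nu)\,P(u,v+s).
\]
The integral in $u$ of the first term is at most $C\N^2D_s(v)$. For $z\ge s$, by \eqref{eq_G} and \eqref{coefficient}, the other two terms are at most
\[
C\N^2z^{-2}\int_0^sq(z+s',v+s')\,ds' .
\]
On the remaining part of either ray, where $z\le2s$, we use $|G_u|\le C\N^2q/z$. Let $V_s(v)$ be the diameter of the set of all values $\delta G(u,v)$, to which we add $f(v+s)-f(v)$ once both rays have reached the centre. Minkowski's inequality and \eqref{q_bounds} give
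\[
\|V_s\|_{L^2}\le C\N^2\Big(\|D_s\|_{L^2}+s^{1/2}\int_0^\infty\min\Big(\frac zs,\frac sz\Big)^{1/2}e(z)\frac{dz}z\Big).
\]
The weight $w_h(s)=\min(1,(h/s)^{1/4})$ varies with exponent at most $1/4$. So Fubini's theorem yields
\begin{equation}\label{variation}
\int w_h\|V_s\|_{L^2}\frac{ds}{s^{3/2}}\le C\N^2\int w_h\|D_s\|_{L^2}\frac{ds}{s^{3/2}} .
\end{equation}
With $h=\infty$ we get $\N\le\eta_0+C\N^3$. All bootstrap assumptions are therefore improved when $\eta_0$ is small.

Let $L=\sup|G_v|$. Then $|P|\le C\min(\N,Lz)$, and along an ingoing ray
\[
\int(P^2+\mu)|P|\,\frac{dz}{z^2}\le C\N^2L .
\]
By \eqref{coefficient} and \eqref{frozen}, $L\le C\sup_I|G_v(u_1,\cdot)|+C\N^2L$. So $L$ stays bounded, and by Lemma \ref{lemma_local} the solution exists on all of $T(I)$.

The same estimates hold on $T([a,b])$, with the corresponding smaller $D_s$ and $\N$. There \eqref{variation} gives $\N\le2N$. It also shows that the integral on its right side is at most $2\|f\|_{[a,b],h}$, which proves the bound on the first term in (c).

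For the underlined quantities we reverse time. By \eqref{reflection}, the analogue $\underline\N$ of $\N$ satisfies $\underline\N\le\|f\|_{[a,b]}+C\underline\N^3$ as long as it is small. It is continuous in $b$ and vanishes for $b=a$, so $\underline\N\le CN$. The bounds on $\uP$, on $\uG_u$ and on the second term in (c) follow as above. Finally, on an ingoing ray, the Cauchy--Schwarz inequality bounds the integral of $|\uP|/z$ over $z_0/2\le z\le z_0$ by $C\underline e(z_0)$. Summing over dyadic $z_0$ completes (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_pulse}]
We fix the additive constants so that $G^n_0\to G_0$ in $L^2$. We advance from $0$ to $U$ in finitely many steps of length at most $\tau$, avoiding the cones $u=\xi_j$. The number $\tau>0$ will be the same for all steps.

Suppose that the conclusions hold with $u_1$ in place of $U$, and that $(G^n,\lambda^n)\to(G,\lambda)$ in $L^2$ on the cone $u_1$. This is true for $u_1=0$. We consider the slab $u_1\le u\le u_2$, where $u_2\le\min(u_1+\tau,U)$.

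\medskip
\emph{Step 1: existence and uniform bounds.}
By \eqref{shape} and \eqref{jacobian}, for large $n$ we have $|G^n|,|\log\lambda^n|\le M$ on the cone $u_1$, with $M$ independent of $u_1$. Choose $\ell<(\xi_J-U)/2$ so small that on every segment $[u,u+\ell]$ of every cone $u\le U$ the base solution has small $y$, small Besov seminorm and almost constant $\lambda$. If $[u_1,u_1+\ell]$ contains some $\xi_j$, then $j<J$, and since $\lambda_u\le0$,
\[
\alpha/\lambda(u_1,\xi_j)\le\alpha\Lambda_j\le\sqrt\eta .
\]
So for small $\eta$ and large $n$, Lemma \ref{lemma_centre} applies to $G^n$ on $[u_1,u_1+\ell]$. If $\tau\le\ell/2$, it covers the part $z\le\ell/2$ of the slab.

In the part $z\ge\ell/2$, formulas \eqref{speed} and Hardy's inequality bound $m$, $(1-\mu)^{-1}$ and $\omega$ in terms of $M$, $\ell$ and $\|G^n\|_{L^2(dy)}$. The same is then true of $|\log\nu^n|$ and of the values of $|G^n|$ and $|\log\lambda^n|$ on $\I$. Assume as a bootstrap that $|G^n|,|\log\lambda^n|\le M+1$ for $v\le u_1+\pi$, and that they are at most $M'$ on the newly entered rays. If $\tau$ is small in terms of $M'$, then $\|G^n\|_{L^2(dy)}$ is bounded in terms of $M$ alone. The values on $\I$ are thus bounded in terms of $M$ and $\ell$, and we let $M'$ exceed this bound by $1$. By \eqref{eq_y} and \eqref{eq_G}, $G^n$ and $\log\lambda^n$ change by $O(\tau)$ along ingoing rays in $z\ge\ell/2$. This closes the bootstrap for some $\tau=\tau(M,\ell)$.

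Since $\uP=\uG-2\phi+\Psi$ and $\phi_y=P/2r$, the second equation in \eqref{eq_G} shows that $\uG^n$ and $\uP^n$ are also bounded, uniformly in $n$. By \eqref{frozen} and its time reverse, $\lambda^nG^n_v$ and $\nu^n\uG^n_u$ change by bounded amounts along rays in $z\ge\ell/2$. Together with \eqref{reflection} and Lemma \ref{lemma_centre}, this bounds the Lipschitz norm for each fixed $n$. By Lemma \ref{lemma_local}, $G^n$ is regular on the slab.

\medskip
\emph{Step 2: convergence in Lagrangian coordinates.}
Let $\Delta$ denote the difference between the $n$-th solution and the base solution at the same point $(u,v)$. Let $e_n$ be the function given by Lemma \ref{lemma_centre}(b), and put $k_n=1+e_n/z$. Both solutions satisfy $m\le C'z^3k_n^2$ and $\omega\le C'k_n$ on the slab. It suffices to prove convergence along a subsequence of any given subsequence. By Helly's theorem we may then assume that $k_n\to k$ pointwise, and boundedly away from $z=0$. By Fatou's lemma $k\in L^1(0,\pi)$.

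Consider a thinner slab, of duration $\tau'$. Put
\[
d(v)=\sup_u\big(|\Delta G|+|\Delta\log\lambda|\big),
\]
and let $d_0$ be the same difference on its first cone. Let $d^\ast$ be the Hardy--Littlewood maximal function of $d$, and let $\bar d(u,v)$ be the quadratic mean of $d^\ast$ over $[u,v]$. For fixed $z$, the $L^2$ norms of $d^\ast$ and $\bar d$ are at most $C\|d\|_{L^2}$.

We have $y=\int_u^v\lambda$ and $\pi-y=\int_v^{u+\pi}\lambda$. Hence \eqref{average} and \eqref{finite_mass} give $|\Delta\log y|+|\Delta P|\le C'd^\ast(v)$. Write the mass equation as
\[
m_v+\frac{\lambda P^2}{2W}\,m=\frac{\lambda P^2}4 .
\]
The coefficient of $m$ is nonnegative, so
\[
|\Delta m|\le C'\int_u^v(|P|+|P^n|)\,d^\ast\le C'z^2k_n\bar d,\qquad
|\Delta\omega|\le C'k_n(z)\,(d^\ast+\bar d\,).
\]
Set
\[
R(u)=\int_u^{u+\pi}\big(|\Delta\omega|+(1+\omega+\omega^n)d^\ast\big)\,dv .
\]
By \eqref{eq_y}, $|\Delta\log\nu|\le C'(d(u)+R(u))$. Since $c=\nu/\nu|_\I$ and $c_y=\omega c$, the same bound holds for $\Delta\F$. It therefore holds for $\Delta G$ and $\Delta\log\lambda$ on $\I$. Along an ingoing ray, these two differences change by at most $C'S(v)$, where
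\[
S(v)=\int\Big(|\Delta\omega|+(\omega+\omega^n)\big(d^\ast(v)+d(u)+R(u)\big)\Big)\,du .
\]
It follows that $\|d\|_{L^2}\le C'(\|d_0\|_{L^2}+\|R\|_{L^2}+\|S\|_{L^2})$.

We split the integrals $R$ and $S$ at $z=\varepsilon$ and $z=\varepsilon'$, where $\varepsilon<\varepsilon'<\ell/2$. For $z\le\varepsilon$ we use the $L^2$ bound on $\mu$ in Lemma \ref{lemma_centre}(b), together with the boundedness of $d$ and $R$. In the middle range we use Minkowski's inequality. For $z\ge\varepsilon'$ we use the Cauchy--Schwarz inequality and the fact that $u$ ranges over an interval of length $\tau'$. The result is
\[
\|R\|_{L^2}+\|S\|_{L^2}\le C'\varepsilon^{1/2}
+\Big(C'\int_\varepsilon^{\varepsilon'}k_n\,dz+C'_{\varepsilon'}\sqrt{\tau'}\Big)\|d\|_{L^2}.
\]
Choose $\varepsilon'$ so that $\int_0^{\varepsilon'}k$ is small, and then choose $\tau'$ small. Neither choice depends on $\varepsilon$. For large $n$ the last term can be absorbed. Letting $n\to\infty$ and then $\varepsilon\to0$, we see that $d$ and $R$ tend to $0$ in $L^2$ if $d_0$ does. Finitely many thin slabs cover $[u_1,u_2]$.

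\medskip
\emph{Step 3: concentration occurs only on the marked ray.}
We now work in the whole region $0\le u\le u_2$, together with the overlapping triangles of Step 1. For a sequence of functions $F^n$ define the concentration
\[
[F^n]_I=\lim_{h\to0}\limsup_{n\to\infty}\|F^n\|_{I,h}.
\]
It has the following properties, all immediate from the definition.
\begin{itemize}
\item It is a seminorm, and it vanishes on uniformly Lipschitz sequences.
\item It is subadditive when $I$ is covered by relatively open intervals.
\item It equals $\limsup\|F^n\|_I$ if $F^n\to0$ in $L^2(I)$.
\item If $F^n$ is bounded and $a^n$ is uniformly Lipschitz, then $[a^nF^n]_I\le[F^n]_I\limsup\sup_I|a^n|$.
\end{itemize}

Take a tube of ingoing rays between two cones $u'<u$, staying away from the centre. From $G_u=\omega\nu(G-\Psi)$ we get
\begin{equation}\label{away}
G^n(u,v)=a^n(v)G^n(u',v)+b^n(v),\qquad a^n=\frac{\lambda^n(u',v)}{\lambda^n(u,v)} .
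\end{equation}
By \eqref{eq_G} and \eqref{coefficient}, $a^n$ and $b^n$ are uniformly Lipschitz. By Step 2, $a^n$ therefore converges uniformly to the same ratio for the base solution. This remains true for tubes which start on $\I$. By time reversal it holds for $(\uG,\nu)$ on outgoing tubes, where the convergence comes from $R\to0$.

We claim that a sufficiently thin tube around any unmarked broken ray has zero concentration at every stage. On the initial cone this follows from \eqref{data}. The tube around the label $\pi$ is formed from the two ends of the initial cone. It is uniformly Lipschitz when it leaves $\I$, by the third term of $\|\cdot\|_\X$, Lemma \ref{lemma_centre} and \eqref{away}. Zero concentration is preserved away from the centre, and at $\I$, by \eqref{away} and \eqref{reflection}.

It remains to cross the centre. Let $I$ and $I'=[a,b]$ be label intervals around the given ray and within the tube, with $I$ in the interior of $I'$. On the cone $a$ the rays of $I$ are away from the centre, so $[G^n(a,\cdot)]_I=0$. Lemma \ref{lemma_centre}(c) then gives $[f^n]_I\le\frac12[f^n]_{I'}$, if $\eta_0$ is small. We can insert arbitrarily many nested intervals between $I$ and $I'$, and $[f^n]_{I'}$ is finite. Hence $[f^n]_I=0$. By (c) again, $G^n$ and $\uG^n$ have zero concentration on the sides of every triangle over a subinterval of $I$. This proves the claim.

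In particular, concentrations at the marked ray do not depend on the label interval chosen around it. So in \eqref{away} we may replace $a^n$ by its limit on the marked ray.

\medskip
\emph{Step 4: the marked ray.}
Let $E_j$ be the concentration of
\[
\lambda(u,\xi_j)\,G^n(u,\cdot)-(-1)^j\alpha\chi_n
\]
at $v=\xi_j$, on a cone $u<\xi_j$. By Step 3 it does not depend on $u$, and $E_0=0$.

Suppose that $\xi_j<u_2$ and $E_j\le\alpha$. Put $A=\alpha\Lambda_j$ and $I=[\xi_j-\varepsilon,\xi_j+\varepsilon]$. Below, $o(1)$ refers to $\varepsilon\to0$, after $n\to\infty$. The seminorm $N$ of Lemma \ref{lemma_centre} for $G^n$ on $I$ satisfies $\limsup N\le CA+o(1)$. By (c), the functions $f^n$ and $\uG^n(\cdot,\xi_j+\varepsilon)$ differ from $G^n(\xi_j-\varepsilon,\cdot)$ by at most $CA^3+o(1)$ in $\|\cdot\|_I$. On $T(I)$ the base solution has $\lambda,\nu=\Lambda_j^{-1}+o(1)$. We carry the outgoing tube to $\I$, where the sign changes by \eqref{reflection}, and let $\varepsilon\to0$. This gives
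\[
E_{j+1}\le E_j+C\alpha^3\Lambda_j^2 .
\]
Hence $E_j\le C\alpha^3B_j\le C\eta\alpha$ by induction, and for small $\eta$ the assumption $E_j\le\alpha$ persists. With Steps 2 and 3, this proves \eqref{shape} on the cone $u_2$.

Next follow $\log\lambda$ and $\log\nu$ along a thin tube around any broken ray. Outside triangles of size $\varepsilon$ at the centre, their increments converge uniformly to those of the base solution. Inside such a triangle, the increments are $o(1)$ for the base solution. For the $n$-th solution they are, by Lemma \ref{lemma_centre}(a), at most $CA^2+o(1)$ at a marked point and $o(1)$ elsewhere. By compactness we obtain \eqref{jacobian}.

It remains to find the sign of the increment on the marked ray itself. We may assume that $\alpha>0$. For small $\varepsilon$ and large $n$, the estimates above give
\begin{equation}\label{signal}
\|f^n-(-1)^jA\chi_n\|_I\le C\eta A .
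\end{equation}
Consider the cones $\xi_j-3/n\le u\le\xi_j-2/n$ and the labels $I_n=[\xi_j-1/n,\xi_j]$. By \eqref{eq_G} and (a) we have $|G^n-f^n|\le CA^3$ there. By \eqref{signal}, if $\eta$ is small, the quadratic mean over $I_n$ of $G^n(u,\cdot)$ minus any constant is at least $c_0A$. On the other hand $G^n=P^n+\Psi^n$, and $|\Psi^n_v|\le Cn|P^n|$ on $I_n$. Thus $n\int_{I_n}(P^n)^2dv\ge c_0A^2$, and so $\mu^n(u,\xi_j)\ge c_0A^2$ by \eqref{eq_m}. Since $\omega^n\ge0$, the ingoing part of the marked ray in $T(I)$ satisfies
\[
\int\omega^n|dy|\ge c_0A^2 .
\]

The outgoing part lies in $T([\xi_j,\xi_j+\varepsilon])$, and $\chi_n$ vanishes on this label interval. By \eqref{signal} and Lemma \ref{lemma_centre}, along this part
\[
\int\omega^n|dy|\le C\eta^2A^2 .
\]
By \eqref{eq_y}, the first integral decreases the logarithm of the Jacobian and the second increases it. For small $\eta$ the first one dominates. Summing over the passages gives \eqref{gain}, and the induction is complete.
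\end{proof}

\section{Nowhere-stability of eternal solutions}

We now convert blue shift into collapse.

\begin{Prop}\label{prop_collapse}
Let the solution with datum $G_0\in\X$ be regular through $J\ge1$ reflections, and let $\xi\in[1,2]$. Then the ball of radius $CB_J^{-1/2}$ around $G_0$ contains a nonempty open subset of $\X$ all of whose solutions form a trapped sphere.
\end{Prop}

The last step of the proof uses the following criterion, which is a variant of the one in \cite{C91}.

\begin{Lemma}\label{lemma_trapped}
There is an absolute constant $K$ with the following property. Let $0<w\le K^{-3}(v_2-U)$. Suppose that on the segment $[U,v_2]$ of the cone $u=U$ the function $G$ is Lipschitz, \eqref{segment} holds, and for one choice of the sign
\begin{equation}\label{strong}
\big\|G(U,\cdot)\mp K\chi\big((\cdot-v_2)/w\big)\big\|_{[U,v_2]}<\eta_0 .
\end{equation}
Then the domain of dependence of this segment contains a trapped sphere.
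\end{Lemma}

\begin{proof}
Put $v_1=v_2-w$, $u_\ast=v_1-Kw$ and $\lambda_0=\lambda(U,U)$. Lemma \ref{lemma_centre} applies on $[U,v_1]$. It gives the solution up to the ray $v=v_1$, on which $y$ is comparable to $\lambda_0(v_1-u)$. On $\{U\}\times[v_1,v_2]$, by \eqref{average} and \eqref{eq_m},
\begin{equation}\label{start}
P=\pm K\chi\big((v-v_2)/w\big)+O(1),\qquad \mu\le C\eta_0^2+C/K\le\tfrac12 .
\end{equation}

We solve the characteristic problem in the rectangle $[U,u_\ast]\times[v_1,v_2]$. In the variables $\kappa=\lambda/(1-\mu)$, $\theta=\lambda P$ and $\zeta=\nu\uP$ the equations read
\begin{gather*}
-\lambda_u=\nu_v=\kappa\nu\mu\frac{W_y}W,\qquad \kappa_u=-\frac{\kappa\zeta^2}{2W\nu},\qquad m_v=\frac{\theta^2}{4\kappa},\\
\theta_u=\frac{\lambda\zeta}{\sin y},\qquad \zeta_v=-\frac{\nu\theta}{\sin y}.
\end{gather*}
This semilinear system is regular at $\lambda=0$. As long as $\lambda>0$ we have $y(u_\ast,v_1)\le y<1$ and $0\le\mu<1$, and both $\lambda$ and $\kappa$ are nonincreasing in $u$. So $\log\nu$ is bounded. Then $(\theta,\zeta)$ solves a linear system with bounded coefficients, and finally $\log\kappa$ is bounded. Hence the solution continues as long as $\lambda>0$, and slightly beyond the first zero of $\lambda$. At such a zero $\mu=1$ and $\lambda_u<0$, so a trapped sphere follows.

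Suppose then that $\lambda>0$ on the whole rectangle. Put
\[
Z(v)=\int_U^{u_\ast}\frac{|\zeta|}{\sin y}\,du .
\]
By Lemma \ref{lemma_centre}(a) we have $Z(v_1)\le C$. The equation for $\theta$ gives
\[
|\theta(u,v)-\theta(U,v)|\le2\lambda_0Z(v).
\]
Now $\sin y$ increases with $v$, and
\[
\int_U^{u_\ast}\frac{\nu\,du}{\sin^2y}\le\frac C{y(u_\ast,v_1)}\le\frac C{K\lambda_0w}.
\]
So the equation for $\zeta$ gives
\[
Z(v)\le C+\frac C{Kw}\int_{v_1}^v(K+Z)\,dv' ,
\]
and $Z\le C$ by Gronwall's inequality. By \eqref{start} we obtain $\theta(u_\ast,v)=\lambda(U,v)(\pm K\chi+O(1))$ and $\kappa\le4\lambda_0$. For large $K$ it follows that $m(u_\ast,v_2)\ge c_0K^2\lambda_0w$. But $y(u_\ast,v_2)\le CK\lambda_0w$. Hence $\mu(u_\ast,v_2)\ge c_0K>1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_collapse}]
We first check that data satisfying \eqref{data} exist for every $G_0\in\X$ and every $\alpha$. Take a smooth $\vartheta$ with $\vartheta(\pi)=1$, $|\vartheta|\le1$ and $\int\vartheta\cos y\,dy=0$, supported very close to $\pi$. Consider
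\[
G_0+\alpha\chi_n-b_n\cos y+a\vartheta,\qquad |a|\le1,
\]
where $b_n\to0$ is determined by \eqref{finite_mass}. By \eqref{weak_lip}, the value of $G(\pi)-\F(G)$ on this function differs from $a$ by at most $|a|/2+o(1)$. So it vanishes for some $a=a_n\to0$. The resulting $G_0^n\in\X$ satisfy \eqref{data}. By scale invariance,
\[
\limsup_{n\to\infty}\|G_0^n-G_0\|_\X\le C\alpha .
\]

Apply Proposition \ref{prop_pulse} with $U=J\pi$ and $\alpha^2=\eta/B_J$. Since $2\sum_{j<J}\Lambda_j^2B_{j+1}\ge B_J^2$, inequality \eqref{gain} gives
\[
\liminf_{n\to\infty}B_J^n\ge B_J+c_0\alpha^2B_J^2=(1+c_0\eta)B_J .
\]
Fixing a large $n$, we obtain a new datum within distance $CB_J^{-1/2}$ of the old one. Its solution is again regular through $J$ reflections, and its value of $B_J$, for the same $\xi$, is larger by a factor of at least $1+c_0\eta/2$. All constants here are absolute, so we may repeat the step.

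Let $\beta$ be the original value of $B_J$. Summing a geometric series, we find data within distance $C\beta^{-1/2}$ of $G_0$ which are regular through $J$ reflections and have arbitrarily large $B_J$.

Let $L$ be a large absolute constant, and take such a datum with $B_J>(1+L)^J\beta$ as the base solution. There is a $j<J$ with
\[
\Lambda_j^2>L(\beta+B_j),
\]
since otherwise $\beta+B_J\le(1+L)^J\beta$ by induction. Put $U=\xi_j-\varepsilon$, with $\varepsilon$ so small that on the segment $[U,\xi_j]$ of the cone $U$
\[
y<\tfrac12,\qquad \sup\lambda<\tfrac32\inf\lambda,\qquad \|G(U,\cdot)\|_{[U,\xi_j]}<\eta_0/2,
\]
and so that $\lambda_\ast=\lambda(U,\xi_j)\le2/\Lambda_j$.

We add a last pulse, of amplitude $\alpha=K\lambda_\ast$. It satisfies
\[
\alpha^2(\beta+B_j)\le4K^2/L .
\]
For large $L$ we thus have $\alpha\le\beta^{-1/2}$, and Proposition \ref{prop_pulse} applies up to the cone $U$, with $j$ in place of $J$. On that cone it gives
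\begin{gather*}
\limsup_{n\to\infty}\|G^n-G-(-1)^jK\chi_n\|_{[U,\xi_j]}\le CK^3/L,\\
\limsup_{n\to\infty}\ \sup_v|\log(\lambda^n/\lambda)|\le CK^2/L .
\end{gather*}
If $L$ and then $n$ are large, $G^n$ satisfies the hypotheses of Lemma \ref{lemma_trapped}, with $v_2=\xi_j$ and $w=1/n$. Fix such an $n$ and call the datum $G_0^\sharp$. Its distance from the original $G_0$ is less than $C\beta^{-1/2}$.

Finally, let a sequence in $\X$ converge to $G_0^\sharp$. Apply Proposition \ref{prop_pulse} with base datum $G^\sharp_0$ and $\alpha=0$. The labels in $[U,\xi_j]$ are unchanged, because they lie in $[0,3]$ modulo $\pi$. The inequalities \eqref{segment} and \eqref{strong} are strict, so by \eqref{shape} and \eqref{jacobian} they hold for all but finitely many members of the sequence. Hence they hold on a neighbourhood of $G_0^\sharp$. By Lemma \ref{lemma_trapped}, every datum in this neighbourhood leads to a trapped sphere.
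\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
Since $\lambda_u\le0$, for each $j<J$
\[
\int_1^2\Lambda_j^{-1}d\xi\le\int_{j\pi}^{(j+1)\pi}\lambda(j\pi,v)\,dv=\pi .
\]
By Jensen's inequality $\int_1^2\Lambda_j^2\,d\xi\ge\pi^{-2}$. Hence $B_J\ge J/\pi^2$ for some $\xi\in[1,2]$, and Proposition \ref{prop_collapse} gives the first assertion.

For an eternal solution $J$ is arbitrary. So every open set which contains its datum also contains a nonempty open set of data that form trapped spheres. None of these is eternal, because $\lambda>0$ throughout a regular solution. The eternal data are therefore nowhere dense.
\end{proof}

\end{document}
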